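\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}

\title{Symplectic geometry and the Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

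\begin{document}

\begin{abstract}
We recover the canonical volume and the numerical Kodaira dimension of a smooth projective variety from its quantum cohomology, provided that the exceptional divisors of some resolution of a minimal model are detected by Gromov-Witten invariants of contracted curves. In every dimension, this reduces the symplectic invariance of both numbers to a non-vanishing statement about terminal singularities. We prove that statement for singularities having a relatively Fano resolution with smooth exceptional divisors.
\end{abstract}

\maketitle

\section{Introduction}
The following question, discussed in \cite{Wu1}, motivates this paper. We work over $\CC$.

\begin{ques}\label{q}
Let $X$ and $X'$ be symplectic deformation equivalent smooth projective varieties. Do they have the same Kodaira dimension and the same canonical volume?
\end{ques}

Uniruledness is a symplectic deformation invariant by Koll\'ar \cite{Kol} and Ruan \cite{Ruan2}, so we only consider non-uniruled varieties. For the related problem about rational connectedness see \cite{Voi,Tian3,Tian4,Wu2}. The Kodaira dimension is known to be invariant for surfaces (see \cite{Li}). Wu \cite{Wu1} treated threefolds when both are obtained from smooth minimal models by blowing up points.

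Tian \cite{Tian4} asked whether the minimal model program (MMP) is symplectic. Extending work of Ruan \cite{Ruan1}, he found non-zero Gromov-Witten invariants on most types of extremal rays of smooth $4$-folds. It is hard to follow the MMP beyond such a first step, because the varieties become singular. We bypass the intermediate steps and impose a condition only on the last one.

By a \emph{minimal model} of $X$ we mean a projective variety $Z$ birational to $X$, with terminal singularities and $K_Z$ nef. Put $n=\dim X$. Then $\vol(X)=K_Z^n$, and we write $\nu(X)$ for the numerical dimension of $K_Z$.

\begin{defn}
A projective resolution $f:W\to Z$ is \emph{visible} if the following holds. For every $\gamma\in H^{2n-2}(W,\QQ)$ having non-zero intersection number with some exceptional divisor, there is a non-zero invariant $\langle\gamma,\alpha_1,\ldots,\alpha_k\rangle^W_{0,\beta}$ with $\beta\neq0$, $f_*\beta=0$ and all $\alpha_i$ of even degree.
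\end{defn}

\begin{thm}\label{thm:inv}
Let $X$ and $X'$ be symplectic deformation equivalent smooth projective varieties of dimension $n\geq3$. Assume that each has a minimal model admitting a visible resolution. Then
\[
\vol(X)=\vol(X'),\qquad \nu(X)=\nu(X').
\]
In particular $X$ is of general type if and only if $X'$ is. If the canonical divisors of the two minimal models are semiample, then $\kappa(X)=\kappa(X')$.
\end{thm}

The semiampleness is the abundance conjecture, a proof of which is announced in \cite{OAI}. Nothing is assumed about the flips and contractions leading from $X$ to $Z$. Visibility can be checked by the following criterion.

\begin{thm}\label{thm:vis}
Let $f:W\to Z$ be a projective resolution of a minimal model. If $-K_W$ is $f$-ample and every exceptional prime divisor is smooth, then $f$ is visible.
\end{thm}

For example, $Z$ may have singular points which are cones over Fano manifolds $(F,L)$ with $-K_F\equiv aL$, $a>1$, and $L$ very ample. These are in general neither complete intersection nor quotient singularities. The singular locus may also have positive dimension. Proposition \ref{prop:vis} gives a weaker sufficient condition.

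Theorem \ref{thm:inv} follows from a formula. The generic big quantum cohomology ring of a non-uniruled variety has a unique local factor containing $[pt]$. Let $e$ be its identity and $\fm$ its maximal ideal, with $\fm^0$ the whole factor. Let $\cK$ be minus the Euler vector field. Precise definitions are in Section \ref{sec:main}.

\begin{thm}\label{thm:formula}
Let $X$ be a smooth projective variety of dimension $n\geq3$ having a minimal model with a visible resolution. Then, with quantum products,
\[
\cK^n e=\vol(X)\,[pt],\qquad \nu(X)=\max\{k\leq n \mid \cK^k\,\fm^{n-k}\neq0\}.
\]
\end{thm}

Indeed, $\cK$, $e$ and $\fm$ depend only on $c_1(X)$ and the genus zero invariants. These are symplectic deformation invariants \cite{LT,Sie}, so Theorem \ref{thm:formula} implies Theorem \ref{thm:inv}.

\begin{rem}
I expect that every minimal model has a visible resolution, but I cannot prove this. Thus Question \ref{q} is not settled in full. Granting the existence of good minimal models, visibility is the only missing statement.
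\end{rem}

Here is the plan of the proof. Iritani's blow-up formula \cite{Iri} lets us replace $X$ by $W$. Extracting birational invariants from factors of quantum cohomology in this way is the idea of the theory of atoms \cite{KKPY}. We then have to show that the exceptional divisors annihilate $\fm^{n-1}$, and that curves passing through the singular points do not change the answer.

Both facts come from a $p$-adic estimate. Quantum K-theory is defined over the integers. By the adelic theorem of Givental and Tonita \cite{GT,Giv}, it contains a Frobenius twist of quantum cohomology at each $p$-th root of unity. In this twist a product of $k$ elements of $\fm$ is roughly divisible by $p^k$, and this forces its leading term to have codimension at least $k$. The argument is modelled on Katz's use of $p$-curvature \cite{Katz}, which was applied to monotone manifolds in \cite{Chen,PS}. Our operator $\rho$ is an analogue of the quantum Adams operations of \cite{BL}.

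\section{Exceptional divisors and Gromov-Witten invariants}\label{sec:div}
Fix a projective resolution $f:W\to Z$ of a minimal model of dimension $n\geq3$. Write
\[
K_W=H+E,\qquad H=f^*K_Z,\qquad E=\sum a_iE_i,\quad a_i>0.
\]
The $E_i$ are all the exceptional prime divisors, and $W$ is not uniruled. The fibers of $f$ are rationally chain connected \cite{HM}, so contracted rational curves cover each $E_i$.

Fix an ample divisor $G$ on $W$. A \emph{minimal curve} of $E_i$ is a contracted rational curve of least $G$-degree through a very general point of $E_i$. Theorem \ref{thm:vis} is a special case of the following version of the argument of Koll\'ar and Ruan.

\begin{prop}\label{prop:vis}
Assume that, for each $i$, the minimal curves of $E_i$ lie in the smooth locus of $E_i$ and have negative $K_W$-degree. Then $f$ is visible.
\end{prop}

\begin{proof}
Given $\gamma$, consider the $E_i$ with $\gamma\cdot E_i\neq0$. Among their minimal curves choose one of least degree $d$, say on $E_1$. Let $\beta$ be its class and $k=-K_W\cdot\beta\geq1$. The cycle
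\[
ev_{1*}\big(ev_2^*G^2\cdots ev_k^*G^2\cap[\overline{M}_{0,k}(W,\beta)]^{vir}\big)
\]
has dimension $n-1$ and is supported on the exceptional locus. Write it as $\sum n_iE_i$.

Suppose that $\gamma\cdot E_i\neq0$ and that a stable map of class $\beta$ passes through a very general point of $E_i$. By the choice of $d$, it is the normalization of a minimal curve of $E_i$. This curve is free in $E_i$ but not in $W$. So $E_i\cdot\beta<0$, while $E_j\cdot\beta\geq0$ for $j\neq i$. Hence $i=1$, and
\[
\langle\gamma,G^2,\ldots,G^2\rangle_{0,\beta}=n_1(\gamma\cdot E_1).
\]

Put $m=-E_1\cdot\beta$. The fiber $M$ of $\overline{M}_{0,1}(W,\beta)$ over a very general point of $E_1$ is smooth and projective of dimension $k+m-2$. The universal curve $\pi$ is a $\PP^1$-bundle, with a section $\Sigma$ contracted by the universal map $u$. The dual of the obstruction bundle is $\pi_*(\omega_\pi\otimes u^*\OO(-E_1))$. Filtering it by the order of vanishing along $\Sigma$, we find the Chern roots $\psi,2\psi,\ldots,(m-1)\psi$.

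Also $u^*G\equiv d(\Sigma+\pi^*\psi)$, so $\pi_*u^*G^2=d^2\psi$. This class is ample, because $M$ maps finitely to the Chow variety. Therefore
\[
n_1=(-1)^{m-1}(m-1)!\,d^{2k-2}\int_M\psi^{k+m-2}\neq0.\qedhere
\]
\end{proof}

Let $T\subset H^{2n-2}(W,\CC)$ be the subspace orthogonal to all the $E_i$, and put
\[
I=T\oplus\CC[pt].
\]

\begin{lem}\label{lem:classical}
Every genus zero invariant of $W$ with $\beta\neq0$ and an insertion from $I$ vanishes.
\end{lem}

\begin{proof}
For $[pt]$ this holds because $W$ is not uniruled. By the exact sequence of the pair $(W,W\setminus\bigcup E_i)$, the space $T$ is spanned by classes of smooth maps from closed oriented surfaces $\Gamma$ to $W\setminus\bigcup E_i$.

Perturb the complex structure slightly and generically near $\Gamma$, keeping it unchanged near the $E_i$. If a non-constant stable map of class $\beta$ meets $\Gamma$, then so does a simple pseudoholomorphic sphere $C$ of bounded area. Transversality for simple curves \cite{MS} gives $-K_W\cdot C\geq1$.

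On the other hand, $C$ is not contained in any $E_i$, so $E\cdot C\geq0$. By Gromov compactness the class of $C$ is effective if the perturbation is small, so $H\cdot C\geq0$. This is a contradiction. So no stable map meets $\Gamma$, and the invariant is zero.
\end{proof}

\section{The main factor of quantum cohomology}\label{sec:main}
Let $X$ be a non-uniruled smooth projective variety. Put $V^k=H^{2k}(X,\CC)$ and $V=\bigoplus V^k$, with the Poincar\'e pairing $(\ ,\ )$. Let $\phi_i\in V^{d_i}$ be a basis of $V^{\geq2}$, and put $\tau=\sum\tau_i\phi_i$. Choose integral classes $D_1,\ldots,D_b$ which span $V^1$ and are non-negative on all curves. They need not be independent. Put $Q^\beta=\prod Q_j^{D_j\cdot\beta}$.

The big quantum product $*$ is defined on $V\otimes\CC[\tau][[Q]]$. Extend scalars to any field $\KK$ containing $\CC[\tau][[Q]]$, and set
\[
\cK=K_X+\sum(d_i-1)\tau_i\phi_i.
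\]
We have $a*[pt]=(a,[pt])[pt]$, so $V^{>0}\otimes\KK$ is a maximal ideal. We call the corresponding local factor the \emph{main factor}. This defines $e$ and $\fm$. The assertions of Theorem \ref{thm:formula} do not depend on the choice of $\KK$ or of the $D_j$.

Put $\partial_{\phi_i}=\partial/\partial\tau_i$ and $\partial_{D_j}=Q_j\partial/\partial Q_j$. For $a\in V^{>0}$, define $\partial_a$ by writing $a$ as a combination of these classes. The choice of combination does not matter on elements algebraic over the structure constants and the $\tau_i$. The quantum connection is $\nabla_a=z\partial_a+a*$. Its fundamental solution $S=1+O(1/z)$ is given by
\[
(Sa,a')=(a,a')+\sum_{\beta,k}\frac{Q^\beta}{k!}\Big\langle a,\tau,\ldots,\tau,\frac{a'}{z-\psi}\Big\rangle_{0,k+2,\beta}.
\]
It satisfies
\begin{equation}\label{eq:S}
S\nabla_a=(z\partial_a+a^{(1)}\cup)S,
\end{equation}
where $a^{(1)}$ is the component of $a$ in $V^1$. As usual, the string and divisor equations extend $*$ and $S$ to all $\tau\in V$.

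\begin{prop}\label{prop:bir}
For each $k\leq n$ and each $c\in\QQ$, the conditions $\cK^k\fm^{n-k}\neq0$ and $\cK^ne=c[pt]$ are birational invariants of $X$.
\end{prop}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to treat a blow-up $\tilde X\to X$ along a smooth center. We use the following theorem \cite[Theorems 1.1 and 5.18]{Iri}.

After adjoining a root of the exceptional Novikov variable $\fq$ and completing at $\fq=\infty$, there is an invertible change of variables $\tilde\tau\mapsto(\tau(\tilde\tau),\ldots)$. It is covered by an isomorphism from the quantum connection of $\tilde X$ to the orthogonal sum of that of $X$ and copies of that of the center. The isomorphism is regular at $z=0$ and preserves the pairings. It induces a product decomposition of the quantum algebra which preserves Euler fields. At $Q=\tilde\tau=0$ and $\fq\to\infty$, we have $\tau\to0$, and the $X$-component of the pull-back of any class $\alpha$ tends to $\alpha$.

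Restrict to the locus where the $H^0$-component of $\tilde\tau$ is zero. There $[pt]$ is a flat section for $\tilde X$. Let $s$ be its $X$-component. By \eqref{eq:S}, $Ss$ is independent of $Q$, $\fq$ and $\tilde\tau$. The asymptotics then give $Ss=[pt]$. Hence $s=\exp(-\tau_0/z)[pt]$, where $\tau_0$ is the $H^0$-component of $\tau(\tilde\tau)$. Regularity at $z=0$ forces $\tau_0=0$ and $s=[pt]$.

So the two main factors correspond, compatibly with $\cK$, the pairing and $[pt]$. Finally, $\cK^ne=c[pt]$ says exactly that $\cK^n$ acts on the main factor by $a\mapsto c\,(a,[pt])[pt]$.
\end{proof}

From now on we take $X=W$ and assume that $f$ is visible. We take for $D_1$ a positive multiple of $H$, and for $D_2$ the pull-back $A$ of an ample divisor on $Z$.

By Lemma \ref{lem:classical}, $\gamma*=\gamma\cup$ for $\gamma\in I$. Thus $I$ is an ideal contained in the main factor, and \eqref{eq:S} gives $S\gamma=\gamma$. Consequently $*$, $\nabla$ and $S$ descend to
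\[
\overline V=V/I.
\]
The space $I^\perp$ is spanned by the $E_i$ and $V^{\geq2}$, and $I^\perp*I=0$. Note that
\begin{equation}\label{eq:b}
\cK-H\in I^\perp\otimes\CC[\tau].
\end{equation}

\section{Quantum K-theory at roots of unity}\label{sec:K}
Identify the complexified topological K-group $K^0(W)\otimes\CC$ with $V$ by the Chern character. The Adams operation $\Psi^m$ acts on $V^k$ by $m^k$. Let $P_j$ be a line bundle with $c_1(P_j)=-D_j$. Put $\Phi_0=1$ and $\Phi_j=1-P_j$ for $1\leq j\leq b$. Choose integral K-classes $\Phi_{b+1},\ldots,\Phi_l$ forming a basis of $V^{\geq2}$, and put $D_i=0$ for $i>b$.

We use variables $x_1,\ldots,x_l$, of which the first $b$ are the Novikov variables. Put $\Lambda=\CC[[x]]$ and $\Lambda_\ZZ=\ZZ[1/N][[x]]$, for a fixed sufficiently divisible $N$. The superscript $(m)$ denotes the substitution $x_i\mapsto x_i^m$.

Let $(1-q)J$ be the permutation-equivariant K-theoretic $J$-function \cite{Giv} at the input $\sum_{i>b}x_i\Phi_i$, over the $\lambda$-ring with $\Psi^m(x_i)=x_i^m$. It is built from Euler characteristics on quotients of moduli spaces of stable maps by products of symmetric groups. So in a basis chosen among the $\Phi_i$, each coefficient of $J$ lies in
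\begin{equation}\label{eq:ring}
\ZZ[1/N][q^{\pm1},(1-q^m)^{-1}:m\geq1].
\end{equation}
At Novikov degree zero, $J=1+\sum_{i>b}x_i\Phi_i/(1-q)+O(x^2)$.

We use the following form of the adelic theorem. The fake K-theoretic cone has been expressed through the cohomological one by quantum Riemann-Roch, as in \cite{GT}.

\begin{thm}[\cite{GT,Giv}]\label{thm:adelic}
There is $\tau(x)\in V\otimes\Lambda$, with $\tau(0)\in V^{\geq2}$, having the following property. Let $S(x,z)$ be the fundamental solution at $\tau(x)$. Let $\zeta$ be a root of unity of order $m\geq1$, and put $q=\zeta\exp(-w)$. Then the Laurent expansion of $J$ at $w=0$ belongs to
\[
\cT_\zeta=\Delta_\zeta\cup\Psi^m\big(S^{(m)}(x,m^2w)\,V[[x,w]]\big).
\]
Here $\Psi^m$ acts only on $V$, the class $\Delta_\zeta\in V((w))$ is invertible, and $\cT_\zeta$ reduces to $V[[w]]$ at $x=0$.
\end{thm}

For $\zeta=1$ we write $z$ in place of $w$. Since $W$ is not uniruled, the $V^0$-component of $J$ is $1$. So $\tau(x)$ has no $V^0$-component. Let $\cA=V\otimes\Lambda$, with the quantum product at $\tau(x)$. Define
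\[
\sigma_i=\exp(-D_i\cup)\,q^{x_i\partial/\partial x_i},\qquad
\theta_i=D_i+x_i\frac{\partial\tau}{\partial x_i},\qquad
\nabla_i=zx_i\frac{\partial}{\partial x_i}+\theta_i*,
\]
and put $y_i=1-\exp_*(-\theta_i)\in\cA$.

Parametrize $\cT_\zeta$ by $V[[x,w]]$ as in the theorem. For $g\in V[[x,z]]$ and a monomial $x^\mu$, equation \eqref{eq:S} shows that $\sigma_i$ acts by
\begin{equation}\label{eq:sigma}
x^\mu g^{(m)}\longmapsto q^{\mu_i}x^\mu\big(\exp(-\nabla_i/m)\,g\big)^{(m)},\qquad z=m^2w.
\end{equation}
In particular $\sigma_i$ preserves $\cT_\zeta$. Therefore the series
\[
J_0=J,\qquad J_j=(1-\sigma_j)J\ \ (1\leq j\leq b),\qquad J_i=(1-\sigma_i)J/x_i\ \ (i>b)
\]
lie in every $\cT_\zeta$. They satisfy $J_i\equiv\Phi_i$ modulo $x$.

Take $\zeta=1$ and $z=0$. Then $J$ corresponds to a unit $u\in\cA$, and $J_i$ corresponds to $\xi_i*u$, where
\[
\xi_0=1,\qquad \xi_j=y_j\ \ (1\leq j\leq b),\qquad \xi_i=y_i/x_i\ \ (i>b).
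\]
So $\xi_i\in\cA$ and $\xi_i\equiv\Phi_i$ modulo $x$. This has two consequences.

First, the $\xi_i$ with $i>0$ span $V^{>0}\otimes\Lambda$. Second, $\partial\tau/\partial x_i\equiv\Phi_i$ for $i>b$. Absorb the $V^1$-component of $\tau(x)$ into the Novikov variables. Then $Q_j=x_j\cdot(\text{unit})$ and the $\tau_i-\tau_i(0)$ form a system of coordinates of $\Lambda$. So we may take $\KK=\Frac\Lambda$ in Section \ref{sec:main}.

Choose among the $\Phi_i$ a basis of $\overline V$, and let $r=\dim\overline V$. The corresponding $J_i$, taken modulo $I$, are the columns of a matrix $F\equiv1 \pmod x$. We regard $F$ as an endomorphism of $\overline V$. The coefficients of $F$ and $F^{-1}$ lie in the ring \eqref{eq:ring}. For every $\zeta$,
\begin{equation}\label{eq:F}
F=\Delta_\zeta\,\Psi^m\,S^{(m)}(x,m^2w)\,U_\zeta,\qquad U_\zeta\in GL_r(\CC[[x,w]]).
\end{equation}
In particular $F$ has no pole at $\zeta$ modulo $(x)^m$.

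From now on $\sigma_i$ denotes the operator $F^{-1}\sigma_iF$. By \eqref{eq:sigma} and \eqref{eq:F}, its matrix has no pole at any root of unity. So its entries lie in $\ZZ[1/N][q^{\pm1}][[x]]$. At $q=1$, the operator $1-\sigma_i$ is multiplication by $y_i$ on $\overline\cA=\cA/I\cA$, written in the basis formed by the chosen $\xi_j$. The $\Lambda_\ZZ$-span $\overline\cA_\ZZ$ of this basis is therefore a subring containing all the $y_i$.

\begin{prop}\label{prop:rho}
Let $\zeta$ have prime order $p\nmid N$. The formula
\[
\rho(a)=U_\zeta^{-1}(a*)^{(p)}U_\zeta\big|_{w=0}
\]
defines a ring homomorphism $\rho:\overline\cA\to\mathrm{Mat}_r(\Lambda)$, with $\rho(ga)=g^{(p)}\rho(a)$ for $g\in\Lambda$. Moreover:
\begin{enumerate}
\item $\rho(y_i)=1-\sigma_i^p$ at $q=\zeta$, and $\rho(\overline\cA_\ZZ)\subset\mathrm{Mat}_r(\Lambda_\ZZ[\zeta])$.
\item If $a\equiv\gamma\in\overline V$ modulo $x$, then $\rho(a)\equiv F^{-1}(\Psi^p\gamma\,\cup)F\big|_{q=\zeta}$ modulo $(x)^p$.
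\end{enumerate}
\end{prop}

\begin{proof}
The formula for $\rho(y_i)$ is the $p$-th power of \eqref{eq:sigma} at $w=0$. It shows that $\rho(y_i)$ is integral, and hence so is $\rho(\xi_i)$. Modulo $(x)^p$, the operator $(a*)^{(p)}$ is $\gamma\cup$, and $S^{(p)}$ is the cup product with a class. So (2) follows from \eqref{eq:F}.
\end{proof}

The constructions of this section are compatible with setting some of the Novikov variables equal to zero.

\section{A $p$-adic estimate}\label{sec:p}
We work in one of two situations:
\begin{enumerate}
\item[(a)] all curve classes are present, and $s=x_1$;
\item[(b)] we set $x_1=0$, and $s=x_2$.
\end{enumerate}
In both, the classes which survive at $s=0$ satisfy $H\cdot\beta=0$, and they include all classes contracted by $f$.

Let $\Lambda^\circ_\ZZ$ be the power series ring over $\ZZ[1/N]$ in the remaining variables other than $s$. Put
\[
\LL=\bigcup_{0\neq g\in\Lambda^\circ_\ZZ}\Lambda_\ZZ^\circ[1/g]((s)).
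\]
This is a Henselian field for the valuation $\ord_s$. For $a\in\overline\cA_\LL=\overline\cA_\ZZ\otimes\LL$, let $\ord_s a$ be the least order of a coordinate of $a$.

Fix a rational number $\lambda\geq0$. Each argument below involves finitely many elements of $\LL$, hence a single $g$, and a prime $p$ which tends to infinity. Put $\pi=\zeta-1$. Let $\FF$ be the fraction field of $\Lambda^\circ_\ZZ[\zeta][1/g^{(p)}]((s))$, with the Gauss valuation
\[
v\Big(\sum c_hs^h\Big)=\min_h\,(\ord_\pi c_h+\lambda h).
\]
Then $v(p)=p-1$, and $v(c^{(p)})\geq p\lambda\ord_s c$ for $c\in\Lambda_\ZZ^\circ[1/g]((s))$. The valuation of a vector or matrix is the least valuation of its entries. We extend $\rho$ semilinearly.

\begin{defn}
An element $a\in\overline\cA_\LL$ has \emph{weight at least $k$} if there is a constant $C$ such that $v(\rho(a))\geq kp-C$ for all large primes $p$.
\end{defn}

Call an eigenvalue $\eta$ of $y_i$ \emph{small} if $\eta=0$ or $\lambda\ord_s\eta\geq1$. Let $e_{\lambda,i}\in\LL[y_i]$ be the idempotent of the small eigenvalues, and put $e_\lambda=\prod_ie_{\lambda,i}$. For $\lambda=0$ this is the image of $e$.

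\begin{lem}\label{lem:weight}
For every monomial $y^\mu$, the element $y^\mu e_\lambda$ has weight at least $|\mu|$.
\end{lem}

\begin{proof}
Fix $i$, and let $B=(\sigma_i-1)/\pi$ act on $\FF^r$ at $q=\zeta$. Then $v(Bu)\geq v(u)-1$, and
\[
\rho(y_i)=-\pi^p\prod_{j=0}^{p-1}\Big(B-\frac{\zeta^j-1}{\pi}\Big).
\]
For $c\in\FF$ we have $Bc=c'B+c''$, with $v(c')=v(c)\leq v(c'')$. So the Gauss valuation on the ring of skew polynomials in $B$ is multiplicative. Each vector is killed by a minimal skew polynomial, which has degree at most $r$.

Decompose $\FF^r=M'\oplus M''$ as the image and the kernel of $\rho(e_{\lambda,i})$. Both are stable under $B$. Split the characteristic polynomial of $y_i$ into the factor with small roots and the remaining factor, and apply $\rho$. We find that $M'$ is killed by a monic integral polynomial in $B$, and that $M''$ is killed by an integral polynomial with reduction $1$. By multiplicativity, right factors of these polynomials have the same form after scaling.

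So for $u\in M'$, the integral span of $u,Bu,\ldots,B^{r-1}u$ is stable under $B$. This gives
\begin{equation}\label{eq:B}
v'(u):=\inf_{j\geq0}v(B^ju)\geq v(u)-r.
\end{equation}
Integral polynomials in $B$ do not decrease $v'$, and those with reduction $1$ preserve it.

Now let $u=u'+u''$ be arbitrary. Choose $h(B)$ of degree at most $r$, with reduction $1$, which kills $u''$. Then
\[
v'(u')=v'(h(B)u')\geq v(h(B)u)-r\geq v(u)-2r.
\]
Hence $v(\rho(y_i^ke_{\lambda,i}))\geq kp-2r$ for all $k\geq0$. Multiply over $i$.
\end{proof}

The next proposition is the only place where visibility is used.

\begin{prop}\label{prop:key}
If $a\neq0$ has weight at least $k$, then $\lambda\ord_s a>k-n+1$.
\end{prop}

\begin{proof}
Suppose not. Multiplying by powers of $s$ and $g$, we may assume that $a$ has weight at least $n-1$, and that $a|_{s=0}$ is a non-zero element of $\overline\cA_\ZZ/(s)$. For the rest of the proof we set $s=0$. Then $\ord_\pi\rho(a)\geq(n-1)p-C$.

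\emph{Step 1.} Expand $a$ in the basis $\xi_i$. Let $x^\alpha$ be minimal for divisibility among the monomials which occur. Let $\gamma\in\overline V$ be the reduction of its coefficient modulo $x$. This is a non-zero rational class.

Fix a monomial $x^\mu$ and take $p>|\mu|$. By Proposition \ref{prop:rho}(2), the coefficient of $x^{p\alpha+\mu}$ in $\rho(a)$ equals the coefficient of $x^\mu$ in $F^{-1}(\Psi^p\gamma\,\cup)F$ at $q=\zeta$. Taking $\mu=0$ and $p\to\infty$, we see that $\gamma$ has no component of degree less than $n-1$. Since $\overline V{}^n=0$, we get $\gamma\in\overline V{}^{n-1}$.

Put $R=F^{-1}(\gamma\cup)F$. Its coefficients are rational functions of $q$ which do not depend on $p$. For large $p$, the order in $\pi$ of the value of such a function at $\zeta$ equals its order at $q=1$. So the estimate for general $\mu$ shows that the poles of $R$ at $q=1$ have bounded order.

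\emph{Step 2.} We show that $R$ has no pole at $q=1$. By \eqref{eq:F}, its order of pole $d$ is also that of
\[
\Theta=S^{-1}(\gamma\cup)S=(\gamma\cup)+O(1/z).
\]
Assume $d\geq1$. Since $\Theta$ commutes with the $\nabla_i$, its coefficient of $z^{-d}$ commutes with the $\theta_i*$. So this coefficient is multiplication by some $a'\neq0$ in $\overline\cA/(s)$. The coordinates of $a'$ have rational coefficients, because $R$ does. Define $x^{\alpha'}$ and $\gamma'\neq0$ for $a'$ as in Step 1.

Near $q=\zeta$, equation \eqref{eq:F} gives
\[
R=p^{1-n}\,U_\zeta^{-1}\,\Theta^{(p)}(p^2w)\,U_\zeta=p^{1-n-2d}w^{-d}\rho(a')+O(w^{1-d}).
\]
Let $R'$ be the coefficient of $x^{p\alpha'}$ in $R$, where $p>|\alpha'|$. Its entries lie in the ring \eqref{eq:ring}. They have poles of order at most $d$ at the $p$-th roots of unity, including $1$, and no poles at roots of order $p^j$ with $j\geq2$. All other cyclotomic polynomials take $\pi$-adic unit values at $\zeta$.

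So the value of $(1-q^p)^dR'$ at $\zeta$ is integral. This value is $p^{1-n-d}\,\Psi^p\gamma'\cup$. For large $p$, this forces $\gamma'\in\overline V{}^{\geq n-1+d}=0$, a contradiction.

\emph{Step 3.} Now $\Theta=\gamma\cup$, so $\gamma\cup$ commutes with quantum multiplication on $\overline V$. Applying this to $1$, we get $c*\gamma=0$ in $\overline\cA/(s)$ for all $c\in V^{>0}$.

Lift $\gamma$ to a rational class in $V^{n-1}$, and pair $E*\gamma$ with $E\in I^\perp$. By the divisor equation,
\[
(E\cdot\beta)^2\langle\gamma,\tau,\ldots,\tau\rangle_{0,\beta}=0
\]
for all contracted $\beta\neq0$ and all $\tau\in V^{\geq2}$. If $E\cdot\beta=0$, then $K_W\cdot\beta=0$ and the invariant vanishes for dimension reasons. So all invariants of contracted classes with the insertion $\gamma$ vanish. Visibility gives $\gamma\in T$. This contradicts $\gamma\neq0$ in $\overline V$.
\end{proof}

\begin{cor}\label{cor:nil}
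We have $\fm^{n-1}\subset I\otimes\KK$. Hence $\fm^n\subset\KK[pt]$ and $I^\perp*\fm^{n-1}=0$.
\end{cor}

\begin{proof}
The $y_ie$ span $\fm$. Apply Lemma \ref{lem:weight} and Proposition \ref{prop:key} in situation (a), with $\lambda=0$ and $|\mu|=n-1$.
\end{proof}

We also need a first order refinement. The main factor lifts uniquely to a $\nabla$-stable direct summand $M_e$ of $V\otimes\KK[[z]]$. Modulo each power of $z$, it is the part on which all the $\nabla_a$ with $a\in V^{>0}$ are nilpotent. It contains $I_z=I\otimes\KK[[z]]$.

\begin{prop}\label{prop:first}
A product of $n-1$ operators $\nabla_a$, with $a\in V^{>0}$, maps $M_e$ into $I_z+zM_e$. A product of $n$ such operators maps $M_e$ into $I_z+z^2M_e$.
\end{prop}

\begin{proof}
The first assertion is Corollary \ref{cor:nil}. By the first assertion and the Leibniz rule, it suffices to prove the second for the $\nabla_i$. The operator $1-\exp(-\nabla_i)$ is $\nabla_i$ times a commuting automorphism. So it suffices to treat
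\[
\mathcal D=(\sigma_{i_1}-1)\cdots(\sigma_{i_n}-1),
\]
working modulo $I$. We use situation (a) with $\lambda=0$.

Choose integers $c_i$ such that $\sum c_iy_i$ is invertible on the complement of the main factor. Invert one element of $\Lambda_\ZZ$ to get a ring $\Lambda'$ over which $e_0$ and this inverse are defined. Modulo any power of $q-1$, iterated commutators of $\sum c_i(1-\sigma_i)$ with a scalar eventually vanish. So the Fitting decomposition of this operator is a decomposition of modules. It gives a direct summand $\mathcal N\subset\Lambda'[[q-1]]^r$ which is stable under all the $\sigma_i$.

Under $U_1$, the module $\mathcal N$ spans $M_e/I_z$. At $q=\zeta$, over the completion of $\FF$, it spans the image of $\rho(e_0)$. Indeed, the $\sigma_i-1$ are topologically nilpotent on that image, and the ranks agree.

By the first assertion, $\mathcal D/z$ induces a linear operator on $\mathcal N/z\mathcal N$. It commutes with the $y_i$, so it is multiplication by some $a=ae_0\in\overline\cA_\LL$. We must show that $a=0$.

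By \eqref{eq:sigma}, the matrix $U_\zeta$ turns $\sigma_i^p$ into the twist of $\exp(-\nabla_i)$, with $z=p^2w$. It also identifies the summands lifting $\rho(e_0)$ to first order in $w$, since a stable lift is unique. Hence on $\mathcal N$, near $q=\zeta$,
\begin{equation}\label{eq:first}
\prod_{k=1}^n(\sigma_{i_k}^p-1)\equiv p^2w\,\rho(a)\pmod{w^2}.
\end{equation}
It is enough to check this on twisted vectors, because the left side is linear modulo $w^2$: any $n-1$ of its factors have product zero at $w=0$.

For the same reason, the left side of \eqref{eq:first} is congruent modulo $w^2$ to
\[
\mathcal P=\prod_{k=1}^n\prod_{j=0}^{p-1}(\sigma_{i_k}-q^j).
\]

We claim that $(\sigma_i-1)^j\mathcal N\subset(q-1)^{j-r}\mathcal N$ for all $j$. Indeed, for fixed $u\in\mathcal N$ and fixed $j$, the order of $(\sigma_i-1)^ju$ at $q=1$ equals its valuation at a root of unity of sufficiently large prime order. This is at least $j-r$ by \eqref{eq:B}.

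Write $\sigma_i-q^j=(\sigma_i-1)-(q^j-1)$. The claim shows that $\mathcal P\mathcal N$ is divisible by $(q-1)^{n(p-r)}$. It vanishes at $\zeta$, so it is also divisible by $1+q+\cdots+q^{p-1}$. Modulo this polynomial there is no $(q-1)$-torsion, so $\mathcal P\mathcal N$ is divisible by the product of the two. The derivative of $1+q+\cdots+q^{p-1}$ at $\zeta$ has valuation $p-2$. Now \eqref{eq:first} gives
\[
v(\rho(a))\geq n(p-r)+(p-2)-2(p-1)=(n-1)p-nr.
\]
So $a=0$ by Proposition \ref{prop:key}.
\end{proof}

\section{Proof of Theorem \ref{thm:formula}}
By Proposition \ref{prop:bir} it suffices to treat $W$. For $a_1,\ldots,a_n\in V^1$ put
\[
Y(a_1,\ldots,a_n)=\int_Wa_1*\cdots*a_n*e.
\]
By Corollary \ref{cor:nil} and \eqref{eq:b}, we have $\cK^ne=Y(H,\ldots,H)[pt]$. Similarly, $\cK^k\fm^{n-k}\neq0$ if and only if $Y$ is not identically zero when its first $k$ arguments equal $H$. So we have to compute $Y$.

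\begin{lem}\label{lem:const}
The values of $Y$ do not depend on $Q_1$.
\end{lem}

\begin{proof}
Extend the pairing by $(u,u')=\int_Wu(z)\cup u'(-z)$. Then
\[
z\partial_a(u,u')=(\nabla_au,u')-(u,\nabla_au').
\]
It follows that the $\nabla$-stable complement of $M_e$ is orthogonal to $M_e$. Let $\Omega$ be the projection of $1$ to $M_e$.

Let $a\in V^1$ and $c\in I^\perp$. Then $\nabla_c\Omega$ is the projection of $c$, so it is orthogonal to $I_z$. Modulo $z^2$ we have
\begin{align*}
z\partial_c(\nabla_a^n\Omega,\Omega)&=(\nabla_a^n\nabla_c\Omega,\Omega)-(\nabla_a^n\Omega,\nabla_c\Omega)\\
&\equiv(\nabla_c\Omega,\nabla_a^n\Omega)+nz\partial_a(\nabla_c\Omega,\nabla_a^{n-1}\Omega)-(\nabla_a^n\Omega,\nabla_c\Omega).
\end{align*}
Each term vanishes modulo $z^2$ by Proposition \ref{prop:first}. Hence $\partial_cY(a,\ldots,a)=0$, and $\partial_cY=0$ by polarization.

The values of $Y$ are homogeneous of degree zero, which means that $\partial_\cK Y=0$. So $\partial_HY=0$ by \eqref{eq:b}.
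\end{proof}

Let $Y_1$ be the form defined in the same way from the main factor of the quantum algebra at $Q_1=0$. Let $Y_2$ be the one at $Q_1=Q_2=0$. Under these specializations other factors may merge with the main one. The next lemma says that they contribute nothing.

\begin{lem}\label{lem:spec}
The form $Y$ is regular at the generic point of $Q_1=0$, and restricts there to $Y_1$. The form $Y_1$ is regular at the generic point of $Q_2=0$, and restricts there to $Y_2$.
\end{lem}

\begin{proof}
We treat both assertions together, in situations (a) and (b). Extend scalars to the $s$-adic completion of the coefficient field, and then to a finite extension over which all characters $\chi$ of the quantum algebra are defined. Let $\OO$ be the valuation ring.

Let $\chi$ be a character other than that of the main factor, and put $\eta=\chi(\cK)$. For $a\in V^{>0}$, homogeneity shows that $\partial_a(\cK*)+a*$ is, up to sign, the commutator of $a*$ with the grading operator. Taking the trace on the local factor of $\chi$ gives
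\[
\chi(a)=-\partial_a\eta.
\]
So $\eta\neq0$, and
\[
\alpha(\chi):=\ord_s\eta=\min_{a\in V^{>0}}\ord_s\chi(a)=\min_i\ord_s\chi(y_i).
\]
The factors which merge with the main one at $s=0$ are those with $\alpha(\chi)>0$. Fix $\alpha>0$, and let $\epsilon$ be the sum of the idempotents with $\alpha(\chi)=\alpha$. It suffices to prove
\begin{equation}\label{eq:goal}
\ord_s\int_Wa_1*\cdots*a_n*\epsilon>0.
\end{equation}

Put $c=\cK-H$. In situation (a), write $H=tD_1$ with $t>0$. Then
\[
\chi(c)=\eta+\partial_H\eta=(1+t\alpha(\chi))\,\eta+\text{higher order terms}.
\]
In situation (b), $H*$ is nilpotent, so $\chi(c)=\eta$. In both cases $\ord_s\chi(c)=\alpha(\chi)$.

Take $\lambda=1/\alpha$. Work modulo $I$; this does not change the factors other than the main one. Let $\mathcal B$ be the $\OO$-algebra, with identity $e_\lambda$, generated by the elements $s^{-\alpha}y_ie_\lambda$. It is finite over $\OO$, and it contains $s^{-\alpha}ae_\lambda$ for all $a\in V^{>0}\otimes\OO$. By Lemma \ref{lem:weight} and Proposition \ref{prop:key}, every element of $s^{(n-1)\alpha}\mathcal B$ has positive order.

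The eigenvalues of $s^{-\alpha}ce_\lambda\in\mathcal B$ are units exactly on the factors making up $\epsilon$. By Hensel's lemma, $\epsilon\in\mathcal B$, and $s^{-\alpha}c\epsilon$ is invertible in $\mathcal B\epsilon$. Therefore
\[
u=(c\epsilon)^{-1}*a_1*\cdots*a_n*\epsilon\in s^{(n-1)\alpha}\mathcal B
\]
has positive order. Pairing with $c$ is well defined modulo $I$, by \eqref{eq:b}. The integral in \eqref{eq:goal} equals $(u,c)$, so it has positive order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The two lemmas give $Y=Y_1$. At $Q_1=0$, quantum multiplication by $H$ is the cup product, by the divisor equation. The identity of the main factor has $V^0$-component $1$. Hence
\[
Y(H,\ldots,H)=H^n=\vol(X).
\]

Put $\nu=\nu(X)$. The class $H^{\nu+1}$ vanishes in cohomology, since it is a limit of classes of positive forms whose mass tends to zero. So $Y$ vanishes whenever more than $\nu$ of its arguments equal $H$.

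Finally, at $Q_1=Q_2=0$ both $H$ and $A$ act by the cup product. With $\nu$ arguments equal to $H$ and the others equal to $A$, we get
\[
Y_2(H,\ldots,H,A,\ldots,A)=H^\nu\cdot A^{n-\nu}>0.
\]
By Lemma \ref{lem:spec}, the corresponding value of $Y=Y_1$ is non-zero.
\end{proof}

\end{document}
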